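\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Con}{\ensuremath{\mathcal{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\tilde M}
\newcommand{\tg}{\tilde g}

\newenvironment{pr}{\begin{proof}[\textbf{Proof:}]}{\end{proof}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Strong cosmic censorship for continuous extensions of spherically symmetric spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the maximal future development of generic spherically symmetric data for the Einstein--scalar field system has no future extension with a continuous Lorentzian metric. No symmetry, field equation or causality condition is imposed on the extension, so the $\Con^0$-formulation of strong cosmic censorship holds for this model. In fact, a trapped spherical singularity is continuously inextendible whenever the Hawking mass stays away from zero and the radial pressure is bounded by a multiple of the squared rate of collapse. This also covers the Oppenheimer--Snyder and Vaidya singularities. Furthermore, the pressure bound cannot be omitted: there is a flat Friedmann universe which satisfies the strong energy condition, collapses to zero volume and nevertheless has a continuous extension.
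\end{abstract}

\section{Introduction}
Strong cosmic censorship is the conjecture that general relativity is generically deterministic: the maximal globally hyperbolic development of generic initial data should have no extension. Its content depends on the regularity required of the extension, and three classes are in common use (cf.\ \cite{DL:17}). These are
\begin{enumerate}
\item metrics of class $\Con^2$,
\item continuous metrics with locally square integrable Christoffel symbols,
\item continuous metrics.
\end{enumerate}
The last class gives the strongest statement, called the $\Con^0$-formulation. It is modelled on the Schwarzschild singularity and is obstructed by the Cauchy horizons of charged or rotating black holes (\cite{Daf:05,DL:17}).

The basic dynamical model in which it is expected to hold is the spherically symmetric collapse of a massless scalar field. Christodoulou proved that generic solutions either disperse or form a black hole with a spacelike singularity (\cite{Chr:91,Chr:93,Chr:99a}). The area radius vanishes at this singularity, so the metric degenerates in coordinates adapted to the symmetry. However, an extension need not respect the symmetry, and the blow-up of curvature says nothing about continuous metrics. To our knowledge it has remained open whether these black holes can be extended continuously.
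\bigskip

Several obstructions to continuous extensions are known. Sbierski (\cite{Sbi:18a,Sbi:18b}) proved that the Schwarzschild spacetime is $\Con^0$-inextendible. His proof uses that timelike curves with the same endpoints are timelike homotopic and that the radial direction is stretched without bound at the singularity. The first property is not available in a general dynamical interior, and the second fails where the scalar field is strong.

Galloway, Ling and Sbierski (\cite{GLS:18}) used maximal curves of continuous metrics to show that globally hyperbolic, timelike complete spacetimes are $\Con^0$-inextendible, see also \cite{MS:19}. Chru\'sciel and Klinger (\cite{CK:18}) gave a conditional result for expanding singularities. Le (\cite{Le:25}) obtained criteria, for restricted classes of extensions, by comparing the volume of small diamonds with its Minkowskian value.

The other published results we know of treat explicit metrics. They include Kasner spacetimes (\cite{Mie:24}) and Friedmann universes without particle horizons (\cite{Sbi:23}). Closest to our problem are the recent theorems of Mosani (\cite{Mos:26}) and Gunara (\cite{Gun:26}) on warped product black holes, and of Mosani, S\"amann and Solanki (\cite{MSS:26}) on a class of Vaidya spacetimes.
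\bigskip

Our starting point is the method of S\"amann (\cite{Sae:16}, building on \cite{CG:12}): a continuous metric is squeezed between metrics with narrower and wider cones, and global hyperbolicity yields compactness of causal curves and maximal curves. We take a maximal curve close to a boundary point of an extension, rotate it slightly out of its orbital plane, and estimate the time separation between the two copies in two ways. Squeezing the metric of the extension between flat metrics shows that its square is asymptotically a polynomial. Squeezing the original metric between product metrics expresses it by the area radius. As a result the radius must vanish at an almost linear rate in proper time, which positive mass forbids (Theorem \ref{thm-local}). No asymptotic expansion of the metric is needed. For the scalar field the hypotheses follow from a maximum principle, and we obtain the $\Con^0$-formulation of strong cosmic censorship (Theorem \ref{thm-scc}).

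One might expect that it suffices for all volumes to shrink to zero, that is, for the singularity to be strong in the sense of Tipler (\cite{Tip:77}, cf.\ \cite{Ori:00}). We show that this is false (Theorem \ref{thm-slow}).
\bigskip

The paper is organized as follows. After fixing our conventions below, we study causal curves near the boundary of an arbitrary extension in Section \ref{sec-box}. Section \ref{sec-coll} contains the main argument. In Section \ref{sec-glob} we deal with the centre of symmetry and with infinity, and in Section \ref{sec-scc} we turn to the Einstein equations. The extendible singularity is constructed in Section \ref{sec-slow}.

\subsection*{Preliminaries}
Manifolds are smooth, connected and Hausdorff. A \emph{spacetime} is a four-manifold $M$ with a continuous, time-oriented Lorentzian metric $g$. Causal curves are locally Lipschitz, and $L$ denotes their Lorentzian length. As in \cite{Sae:16}, $(M,g)$ is \emph{globally hyperbolic} if it is non-totally imprisoning and its causal diamonds are compact. We use two known results.

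\begin{thm}\label{thm-sae}(\cite[Corollaries 2.9 and 3.4, Theorems 3.2 and 6.3]{Sae:16})
Let $(M,g)$ be globally hyperbolic.
\begin{enumerate}
\item If $K\subseteq M$ is compact, then so is $J^+(K)\cap J^-(K)$.
\item Every sequence of causal curves from $x$ to $y$ has a subsequence $(\sigma_k)_k$ which, suitably parametrized, converges uniformly to a causal curve $\sigma$ with $L(\sigma)\geq\limsup L(\sigma_k)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm-lls}(\cite{LLS:21})
Let $g$ be of class $\Con^1$. A causal curve of positive length that is longest among the causal curves with the same endpoints is, when parametrized by proper time, a timelike $\Con^2$-solution of the geodesic equation.
\end{thm}

\begin{defi}
An \emph{extension} of $(M,g)$ is a four-manifold $\tM$ with a continuous Lorentzian metric $\tg$, together with an isometric $\Con^1$-embedding of $M$. We identify $M$ with its image. The spacetime is \emph{future $\Con^0$-inextendible} if in no extension a future directed causal curve of $M$ has a future endpoint in $\tM\setminus M$.
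\end{defi}
In particular, the future boundary $\partial^+M$ of \cite{GLS:18} is then empty in every extension.

\begin{defi}
On $\R\times\R^3\ni(t,y)$ put $u=t-|y|$, $v=t+|y|$, $\omega=y/|y|$ and $\pi=(u,v)$. A \emph{spherically symmetric spacetime} is a bounded, rotation invariant open set $M\subseteq\R\times\R^3$ with a continuous Lorentzian metric, time-oriented by $\partial_t$, which off the \emph{centre} $\{y=0\}$ reads
\[
g=g_Q+r(u,v)^2d\omega^2,\qquad g_Q=-\Omega(u,v)^2du\,dv .
\]
We require the \emph{Penrose diagram} $Q=\pi(M)$ to be causally convex: if $(u,v),(u',v')\in Q$, then $([u,u']\times[v,v'])\cap\{u\leq v\}\subseteq Q$.
\end{defi}
The centre may be empty. The functions $u,v$ are non-decreasing along future directed causal curves, and $dt$ is timelike. Hence the causal curves between two points stay in a compact set and have bounded Euclidean length. By the limit curve theorem (\cite[Theorem 1.5]{Sae:16}), $(M,g)$ is globally hyperbolic.

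A \emph{future boundary point} of $Q$ is a point $b=(u_*,v_*)\notin Q$ which is the future limit of a causal curve in $Q$. Partial derivatives are written as subscripts. Where $r$ is $\Con^1$, the \emph{Hawking mass} $m$ is defined by
\[
\frac{2m}{r}-1=-g(\nabla r,\nabla r)=\frac{4r_ur_v}{\Omega^2}.
\]

\section{Causal curves near a boundary point}\label{sec-box}
Throughout this section $(\tM,\tg)$ is an extension of a globally hyperbolic spacetime $(M,g)$. We show that, close to suitable boundary points, the time separation and the maximal curves look like those of Minkowski space.

Let $\eta$ and $e$ be the Minkowski and the Euclidean metric on $\R^4$, and put $\|x\|=|x^0|+\frac12|\vec x|$. A \emph{box} at $p\in\tM$ is a coordinate neighborhood $V=\{\|x\|<\delta\}$ centred at $p$ such that $\tg(p)=\eta$ and
\[
\eta-\tfrac12e\leq\tg\leq\eta+\tfrac12e\quad\text{on }V .
\]
In a box, non-zero vectors with $|\vec X|\leq\frac12|X^0|$ are timelike, and causal vectors satisfy $|\vec X|<2|X^0|$. So $x^0\pm\frac12|\vec x|$ are monotone along causal curves. Consequently a causal curve in $V$ stays in every ball $\{\|x\|\leq\delta'\}$ that contains its endpoints, and the lengths of all causal curves in $V$ are bounded.

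The following continuity argument goes back to \cite{Sbi:18b} and \cite{GLS:18}.

\begin{lem}\label{lem-hom}
Let $V$ be a box and let $\sigma_\kappa\colon[0,1]\to\tM$ be causal curves depending continuously on a parameter $\kappa$ in an interval, with all endpoints in $M\cap V$. Suppose that all of them lie in $M$, or that all of them lie in $V$. If one of them lies in $M\cap V$, then all do.
\end{lem}
\begin{pr}
The set of $\kappa$ for which $\sigma_\kappa$ lies in $M\cap V$ is open. Let $\kappa_n\to\kappa$ with $\kappa_n$ in this set. The endpoints of the $\sigma_{\kappa_n}$ lie in a compact subset of $M\cap V$. Hence these curves stay in a compact subset of $V$ and, by Theorem \ref{thm-sae}(i), in a compact subset of $M$. So does their limit $\sigma_\kappa$.
\end{pr}

\begin{defi}
An \emph{exit} is a box $V$ at a point $p\notin M$ such that the \emph{axis} $\gamma(s)=(-s,0)$, $0<s<\delta$, lies in $M$ and $\partial_0$ is future directed along it. We call $p$ the \emph{tip} of the exit.
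\end{defi}

\begin{lem}\label{lem-exit}
Suppose that a future directed causal curve $\sigma\colon[0,1)\to M$ converges to $q\notin M$. Then there are exits with infinitely many different tips, whose axes avoid any given $\Con^1$-curve in $M$.
\end{lem}
\begin{pr}
Take a box at $q$. We may assume that $\sigma$ lies in $\{\|x\|<\delta/20\}$ and that $x^0$ increases along it. Let $B\subseteq M\cap\{\|x\|<\delta/20\}$ be a coordinate ball around $\sigma(0)$. We claim that for every $x\in B$ the vertical segment from $x$ to $x'=(\delta/2,\vec x)$ leaves $M$.

Suppose it does not. Move its lower endpoint within $B$ to $\sigma(0)$ and then along $\sigma$. The straight segments from these points to $x'$ are timelike, so by Lemma \ref{lem-hom} they lie in $M$. Thus $\sigma$ is contained in the compact set $J^+(\sigma(0))\cap J^-(x')\subseteq M$, contradicting $q\notin M$.

After an affine change of coordinates, the first point outside $M$ on each of the vertical segments is the tip of an exit. Almost every vertical line misses the given curve, since its projection to $\R^3$ has measure zero.
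\end{pr}

Given an exit, let $W$ be the component of $M\cap V$ that contains the axis. Write $\tau(x,y)$ for the supremum of the lengths of the future directed causal curves \emph{in $W$} from $x$ to $y$, and $\tau(x,y)=0$ if there are none. A curve in $W$ attaining the supremum is called \emph{maximal}. We never compare $\tau$ with the time separation of $M$, which is why we need no information on homotopy classes of causal curves. Part (i) of the next lemma is taken from \cite{GLS:18}.

\begin{lem}\label{lem-cone}
\leavevmode
\begin{enumerate}
\item The convex set $D=\{2|\vec x|<-x^0<\delta/4\}$ is contained in $W$.
\item Two points joined by a causal curve in $W$ are joined by a maximal one.
\end{enumerate}
\end{lem}
\begin{pr}
(i) Let $z\in D$ and let $s>0$ be small. The broken segments from $\gamma(\delta/2)$ through $(z^0,\kappa\vec z)$ to $\gamma(s)$, $0\leq\kappa\leq1$, are timelike. For $\kappa=0$ we get part of the axis, so Lemma \ref{lem-hom} applies.

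(ii) Apply Theorem \ref{thm-sae}(ii) to a maximizing sequence. The sequence stays in a compact subset of $V$, so the limit lies in $W$.
\end{pr}

Let $\tau_\eta$ denote the time separation of Minkowski space.

\begin{lem}\label{lem-blow}
Let $\lambda_j\searrow0$ and $x_j,y_j\in D$ with $x_j/\lambda_j\to x$ and $y_j/\lambda_j\to y$. Then
\[
\tau(x_j,y_j)/\lambda_j\to\tau_\eta(x,y).
\]
Suppose that this limit is positive, that $z_j$ lies on a maximal curve from $x_j$ to $y_j$, and that $\tau(x_j,z_j)=\kappa\,\tau(x_j,y_j)$. Then $z_j/\lambda_j\to(1-\kappa)x+\kappa y$.
\end{lem}
\begin{pr}
The curves in question stay within distance $O(\lambda_j)$ of the tip, where $\eta-\eps_je\leq\tg\leq\eta+\eps_je$ with $\eps_j\to0$. By the first inequality, a causal curve is at most as long as its chord is for the flat metric $\eta-\eps_je$, and this chord is causal for that metric. By the second, the segment from $x_j$ to $y_j$, which lies in $W$, is at least as long for $\tg$ as for $\eta+\eps_je$ whenever it is timelike for the latter. This proves the first claim.

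The upper bound also applies to the two pieces of the maximal curve. So every accumulation point $z$ of the bounded sequence $z_j/\lambda_j$ lies in the Minkowski diamond of $x$ and $y$ and satisfies
\[
\tau_\eta(x,z)\geq\kappa\,\tau_\eta(x,y),\qquad\tau_\eta(z,y)\geq(1-\kappa)\,\tau_\eta(x,y).
\]
The equality case of the reverse triangle inequality gives $z=(1-\kappa)x+\kappa y$.
\end{pr}

\section{Collapsing spheres}\label{sec-coll}
From now on $(M,g)$ is spherically symmetric. The axis of an exit leaves every compact subset of $M$, so $\pi(\gamma(s))$ converges to a future boundary point $b$ as $s\to0$. We say that the exit \emph{lies over} $b$. In this section we exclude exits over points of the following kind.

\begin{defi}\label{def-coll}
A future boundary point $b=(u_*,v_*)$ with $u_*<v_*$ is a \emph{collapse point} if there is a rectangle $\Rec=(u_0,u_*)\times(v_0,v_*)\subseteq Q$ on which $g_Q$ and $r$ are $\Con^1$, possibly after a $\Con^1$-change of coordinates, and
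\begin{enumerate}
\item $r_u<0$ and $r_v<0$ on $\Rec$, and $r\to0$ at $b$,
\item $m\geq m_0$ on $\Rec$ for some $m_0>0$,
\item for some $N>0$ the function $r^N$ is convex along every affinely parametrized timelike geodesic in $\T=\pi^{-1}(\Rec)$.
\end{enumerate}
\end{defi}
We always shrink $\Rec$ so that $r\leq m_0$. Causal curves with endpoints in $\T$ stay in $\T$, and $r$ decreases along them. For $g_Q$-causal vectors $X$ the reverse Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-rcs}
(Xr)^2\geq\Big(\frac{2m}{r}-1\Big)|g_Q(X,X)|\geq\frac mr\,|g_Q(X,X)| .
\end{equation}

Condition (iii) follows from an upper bound on the radial pressure. Let $G$ be the Einstein tensor. For a unit timelike vector $X$ on $Q$, let $X^*$ be a unit vector on $Q$ orthogonal to it.

\begin{lem}\label{lem-press}
Assume (i) and (ii), with $g_Q\in\Con^1$ and $r\in\Con^2$. Then (iii) holds if there is $K\geq0$ such that
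\begin{equation}\label{eq-press}
G(X^*,X^*)\leq K\,(Xr/r)^2\quad\text{for all unit timelike vectors $X$ on }\Rec .
\end{equation}
\end{lem}
\begin{pr}
The radial components of $G$ contain no second derivatives of $g_Q$. They are related to the Hessian of $r$ on $Q$ by the standard identity
\[
\nabla^2r(X,X)=-\frac m{r^2}-\frac r2\,G(X^*,X^*).
\]
By \eqref{eq-rcs} and homogeneity, $r\nabla^2r(X,X)\geq-(1+K/2)(Xr)^2$ for all timelike $X$. Now let $(X,\dot\omega)$ be the velocity of a timelike geodesic in $\T$. Then $\nabla_XX=r|\dot\omega|^2\nabla r$ on $Q$, and $r^2|\dot\omega|^2\leq|g_Q(X,X)|$. Using \eqref{eq-rcs} again,
\[
r\ddot r=r\nabla^2r(X,X)-r^2|\dot\omega|^2\Big(\frac{2m}r-1\Big)\geq-(2+K/2)\,\dot r^2 .
\]
So (iii) holds with $N=3+K/2$.
\end{pr}

\begin{lem}\label{lem-len}
A future directed causal curve in $\T$ that starts at radius $r_1$ has length at most $\frac23r_1^{3/2}m_0^{-1/2}$. Its projection to the unit sphere has length at most $2(r_1/m_0)^{1/2}$.
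\end{lem}
\begin{pr}
If the velocity is $(X,\dot\omega)$, then both its Lorentzian norm and $r|\dot\omega|$ are at most $|g_Q(X,X)|^{1/2}\leq(r/m_0)^{1/2}|\dot r|$. Now integrate.
\end{pr}

So the radius cannot vanish faster than the power $2/3$ of the remaining proper time. An extension would force the opposite behaviour.

\begin{prop}\label{prop-main}
Suppose that an exit lies over a collapse point, and put $R(s)=r(\gamma(s))$. Then
\[
\limsup_{\lambda\to0}\frac{R(\lambda/8)}{R(\lambda)}\leq\frac18 .
\]
\end{prop}
\begin{pr}
Let $\lambda_j\searrow0$ be a sequence along which the quotient converges to the upper limit, which we call $\mu$. We may assume that $\gamma(s)\in\T$ for $s\leq\lambda_1$. Put $R_j=R(\lambda_j)$.
\medskip

\emph{Step 1: Maximal curves.} Choose $\lambda_j'>0$ with $\lambda_j'/\lambda_j\to0$ and $R(\lambda_j')/R_j\to0$. Let $\sigma_j$ be a maximal curve from $\gamma(\lambda_j)$ to $\gamma(\lambda_j')$, and let $\ell_j$ be its length. By Theorem \ref{thm-lls}, applied in $W\cap\T$, it is a timelike geodesic. We parametrize it affinely on $[0,1]$ and \emph{backwards}, so that $\sigma_j(1)=\gamma(\lambda_j)$. Lemma \ref{lem-blow} gives
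\[
\ell_j/\lambda_j\to1,\qquad\sigma_j(t)/\lambda_j\to P_0(t):=(-t,0).
\]
The functions $\rho_j(t)=r(\sigma_j(t))/R_j$ are increasing, with $\rho_j(0)\to0$ and $\rho_j(1)=1$. After passing to a subsequence they converge pointwise to some $\rho\colon[0,1]\to[0,1]$. By (iii), $\rho^N$ is convex. Hence $\rho$ is continuous on $(0,1)$ and
\begin{equation}\label{eq-zero}
\rho(t)^N\leq t .
\end{equation}
If $t>1/8$, then $\sigma_j(t)$ lies in the past of $\gamma(\lambda_j/8)$ for large $j$, by Lemma \ref{lem-blow}. Thus $\rho(t)\geq\mu$ for $t>1/8$, and it suffices to prove $\rho(t)\leq t$ on $(0,1)$.
\medskip

\emph{Step 2: Rotated copies.} By conservation of angular momentum, the angular part of $\sigma_j$ lies on a great circle. Introduce latitude $\psi$ and longitude $\vartheta$ on the sphere such that this circle passes through the poles and $\sigma_j(1)$ has $\psi=\vartheta=0$. By Lemma \ref{lem-len}, $|\psi|+|\vartheta|=o(1)$ uniformly on $J^+(\sigma_j(1))\cap\T$. In particular $\vartheta=0$ along $\sigma_j$. With $\theta=R_j\vartheta/\ell_j$ we have
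\begin{equation}\label{eq-warp}
\ell_j^{-2}g=g_j+f^2d\theta^2,\qquad g_j=\ell_j^{-2}(g_Q+r^2d\psi^2),\qquad f=\frac{r\cos\psi}{R_j},
\end{equation}
where neither $g_j$ nor $f$ depends on $\theta$. We write curves as $(\beta,\theta)$ with $\beta=(u,v,\psi)$. Thus $\sigma_j=(\beta_j,0)$, the curve $\beta_j$ has unit speed for $g_j$, and $f\leq\rho_j\leq1$ along it. Put $\sigma_j^a=(\beta_j,a)$.

Fix $0<c<1/10$ and let $I_c=[4c,1-4c]$. Let $t\in I_c$ and $|a|\leq c$. Following $\beta_j$ with piecewise linear $\theta$, we obtain a causal curve from $\sigma_j(t+c)$ through $\sigma_j^a(t)$ to $\sigma_j(t-c)$. These curves depend continuously on $a$, so they lie in $W$ by Lemma \ref{lem-hom}. Consequently $\sigma_j^a(t)\in W$, and the accumulation points of $\sigma_j^a(t)/\lambda_j$ lie in the Minkowski diamond between $P_0(t+c)$ and $P_0(t-c)$. There $|\vec x|\leq c$ and $-x^0\geq3c$, so $\sigma_j^a(t)\in D$ for large $j$.

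Next let $t<t'$ in $I_c$ and $|a|,|a'|\leq c$. Then:
\begin{quote}
$(*)$\quad A causal curve $(\beta,\theta)$ in $M$ from $\sigma_j^{a'}(t')$ to $\sigma_j^a(t)$ lies in $W$ if and only if $(\beta,0)$ does.
\end{quote}
Indeed, by \eqref{eq-warp} the curves $(\beta,\kappa\theta)$, $0\leq\kappa\leq1$, are causal. Their endpoints lie in $W$, so Lemma \ref{lem-hom} applies.

The curve $(\beta,0)$ is at least as long as $(\beta,\theta)$. Therefore $(*)$ shows that $\sigma_j^c|_{I_c}$ lies in $W$ and is maximal. Applying $(*)$ to the reflection $(\beta,\theta)\mapsto(\beta,c-\theta)$ we also get
\begin{equation}\label{eq-sym}
F_j(t,t'):=\ell_j^{-2}\,\tau\big(\sigma_j^c(t'),\sigma_j(t)\big)^2=\ell_j^{-2}\,\tau\big(\sigma_j(t'),\sigma_j^c(t)\big)^2 .
\end{equation}

\emph{Step 3: The time separation seen from $M$.} Let $t,t'\in I_c$ with $t'-t>c$. Let $h$ be continuous on $[t,t']$ with $\int h=1$ and $c|h|\leq1$. The curve over $\beta_j|_{[t,t']}$ with $\theta(s)=c\int_t^sh$ is causal and lies in $W$ by $(*)$. Hence
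\begin{equation}\label{eq-low}
F_j(t,t')^{1/2}\geq\int_t^{t'}\sqrt{1-c^2\rho_j^2h^2}\,ds .
\end{equation}
A constant $h$ gives $F_j(t,t')\geq(t'-t)^2-c^2>0$.

Conversely, let $(\beta,\theta)$ be any causal curve in $W$ from $\sigma_j^c(t')$ to $\sigma_j(t)$, of length $\ell_j\Lambda$. Along it $f\geq\rho_j(t)-o(1)$. By $(*)$ and the maximality of $\sigma_j$, the $g_j$-length of $\beta$ is at most $t'-t$. By \eqref{eq-warp} and Minkowski's inequality, this length is at least $(\Lambda^2+(\int f|d\theta|)^2)^{1/2}$. Therefore
\begin{equation}\label{eq-up}
F_j(t,t')\leq(t'-t)^2-c^2\rho_j(t)^2+o(1).
\end{equation}

\emph{Step 4: The time separation seen from the box.} Pass to a subsequence, depending on $c$, along which the endpoints of $\sigma_j^c|_{I_c}$ divided by $\lambda_j$ converge. By Lemma \ref{lem-blow}, $\sigma_j^c(t)/\lambda_j\to P_c(t)$ for $t\in I_c$, where $P_c$ is a straight timelike line with unit speed. Consider the polynomial
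\[
F(t,t')=-\eta\big(P_c(t')-P_0(t),\,P_c(t')-P_0(t)\big).
\]
For $t'-t>c$ the two sides of \eqref{eq-sym} are bounded away from zero. By Lemma \ref{lem-blow} they converge to $F(t,t')$ and $F(t',t)$, respectively. So $F$ is symmetric. It has degree two, and $t^2$ and $t'^2$ have coefficient $1$. Hence
\[
F(t,t')=(t'-t)^2-c^2H_c(t,t'),\qquad H_c(t,t')=A_c\,tt'+B_c(t+t')+C_c .
\]
By Step 3, $\rho(t)^2\leq H_c(t,t')\leq1$ for $t,t'\in I_c$ with $t'-t>c$.
\medskip

\emph{Step 5: Conclusion.} The last bound shows that $A_c,B_c,C_c$ remain bounded as $c\to0$. So along some sequence $c\to0$ the $H_c$ converge to a polynomial $H=A\,tt'+B(t+t')+C$. Let $j\to\infty$ in \eqref{eq-low} and expand in $c$. For $0<t<t'<1$ and every continuous $h$ with $\int_t^{t'}h=1$ we obtain
\begin{equation}\label{eq-H}
\rho(t)^2\leq H(t,t')\leq(t'-t)\int_t^{t'}\rho^2h^2\,ds .
\end{equation}
Take $h$ constant and let $t'\to t$. This gives $\rho(t)^2=At^2+2Bt+C$ on $(0,1)$. By \eqref{eq-zero} we have $C=0$. Hence $B\geq0$ and $\rho(s)^2\leq C's$ for some $C'$.

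Now take $h(s)=1/(s\log(t'/t))$. Then \eqref{eq-H} gives $H(t,t')\leq C'/\log(t'/t)$, and $t\to0$ yields $Bt'\leq0$. Thus $B=0$ and $\rho(t)=\sqrt A\,t$ on $(0,1)$. Finally $A\leq1$, because $\rho\leq1$.
\end{pr}

\begin{thm}\label{thm-local}
No extension of a spherically symmetric spacetime has an exit over a collapse point.
\end{thm}
\begin{pr}
Suppose there is one. The part of the axis to the future of $\gamma(s)$ has length at least $s/\sqrt2$. So Lemma \ref{lem-len} gives $R(s)\geq c\,s^{2/3}$ for small $s$ and some $c>0$. On the other hand, Proposition \ref{prop-main} gives $R(8^{-k}s)\leq5^{-k}R(s)$ for small $s$ and all $k$. Hence $4^{-k}c\,s^{2/3}\leq5^{-k}R(s)$, which is false for large $k$.
\end{pr}

\section{The centre and infinity}\label{sec-glob}
The Penrose diagram of a black hole has two further kinds of future boundary points. We will treat the end of the centre without any information on the metric near it.

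\begin{defi}
A future boundary point $(u_*,v_*)$ is \emph{central} if $u_*=v_*$. It is \emph{at infinity} if for every $\eps>0$ the set $Q\cap\big((u_*-\eps,u_*)\times(v_*-\eps,v_*)\big)$ contains compact $g_Q$-causal curves of arbitrarily large length.
\end{defi}
By causal convexity the only possible central point is the future endpoint of the centre. The next lemma adapts an argument of Sbierski (\cite{Sbi:18a,Sbi:18b}), in which the angular motion of a curve is shortened and completed early.

\begin{lem}\label{lem-rad}
Let $\gamma$ be the axis of an exit, suppose that it avoids the centre, and let $0<s_0<\delta$. Then there is $s_1\in(0,s_0)$ with the following property. For every $s\in(0,s_1)$, each causal curve in $Q$ from $\pi(\gamma(s_1))$ to $\pi(\gamma(s))$ has a lift with constant $\omega$ which is part of a causal curve in $W$ from $\gamma(s_0)$ to $\gamma(s)$.
\end{lem}
\begin{pr}
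Parametrize the axis from $\gamma(s_0)$ onwards by the length $l\in[0,l_*)$ of $\pi\circ\gamma$ with respect to $r^{-2}g_Q$. A curve over $\pi\circ\gamma$ is causal exactly if its angular part is $1$-Lipschitz in $l$. The angular part $\omega(l)$ of $\gamma$ is $\Con^1$ with $|\omega'|<1$, and its image has measure zero in the sphere. Fix a small $\eps>0$. By a small deformation of $\omega$ within $(0,2\eps)$ that keeps $|\omega'|<1$, we may arrange that $\omega$ never meets $-\omega(\eps)$. The number
\[
l_1=\eps+\sup_{l\geq\eps}\,\mathrm{dist}\big(\omega(\eps),\omega(l)\big)
\]
is less than $l_*$. This is clear if $l_*=\infty$, and follows from $|\omega'|<1$ otherwise. Let $s_1$ correspond to a parameter greater than $l_1$ and $2\eps$, and let $s<s_1$ correspond to $l$.

For $\kappa\in[\eps,l]$ replace $\omega|_{[\eps,\kappa]}$ by the path that follows the shortest arc from $\omega(\eps)$ to $\omega(\kappa)$ with unit speed and then rests. This defines a continuous family of causal curves from $\gamma(s_0)$ to $\gamma(s)$. Its last member has constant $\omega$ on $[l_1,l]$. Linear interpolation in $(u,v)$ now deforms the piece between $s_1$ and $s$ into any given causal curve of $Q$ with the same endpoints. All these curves lie in $M$, hence in $W$ by Lemma \ref{lem-hom}.
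\end{pr}

\begin{thm}\label{thm-glob}
Let $(M,g)$ be spherically symmetric. Suppose that every future boundary point of $Q$ is a collapse point, central or at infinity. Then $(M,g)$ is future $\Con^0$-inextendible.
\end{thm}
\begin{pr}
Otherwise Lemma \ref{lem-exit} gives an extension with two exits that have different tips and whose axes avoid the centre. Consider one of them, with tip $p$, lying over $b=(u_*,v_*)$. By Theorem \ref{thm-local}, $b$ is not a collapse point.

Let $s_0,s_1$ be as in Lemma \ref{lem-rad}. Both $u$ and $v$ increase strictly along the axis. So for small $\eps$, every compact causal curve in $Q\cap((u_*-\eps,u_*)\times(v_*-\eps,v_*))$ is part of a causal curve from $\pi(\gamma(s_1))$ to some $\pi(\gamma(s))$. It therefore has a lift of the same length in the ball $\{\|x\|\leq s_0\}$ of $V$. Lengths are bounded in $V$, so $b$ is not at infinity.

Thus $b$ is central, and a final segment of the centre lies in $\{\|x\|\leq s_0\}$. Since $s_0$ was arbitrary, the centre converges to $p$ in $\tM$. This cannot hold for two different tips.
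\end{pr}

\section{Strong cosmic censorship}\label{sec-scc}
We now consider the Einstein--scalar field system $\mathrm{Ric}=2\,d\phi\otimes d\phi$, $\Box_g\phi=0$. In spherical symmetry it gives
\begin{align}
r\,r_{uv}&=-r_ur_v-\tfrac14\Omega^2=-\frac{m\,\Omega^2}{2r},\label{eq-r}\\
(\Omega^{-2}r_v)_v&=-r\,\Omega^{-2}\phi_v^2,\label{eq-ray}\\
m_v&=-2r^2\Omega^{-2}r_u\phi_v^2,\label{eq-m}\\
(r\phi_u)_v&=-r_u\phi_v,\label{eq-phi}
\end{align}
and the same equations with $u$ and $v$ exchanged.

\begin{defi}
A \emph{censored solution} is a spherically symmetric spacetime with a scalar field $\phi$ such that the following hold.
\begin{enumerate}
\item Off the centre, $r$, $m$ and $\phi$ are $\Con^1$, the equations above hold classically, $r_u<0$ and $m\geq0$.
\item The future boundary of $Q$ consists of an ingoing null segment $\mathcal I^+$, its future endpoint $i^+$, and possibly the future endpoint $b_0$ of the centre together with a strictly spacelike open arc $\mathcal B$ from $b_0$ to $i^+$. Here $r\to\infty$ along the outgoing null rays ending on $\mathcal I^+$, and $r$ extends continuously by zero to $\mathcal B$.
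\end{enumerate}
\end{defi}

Let $\mathcal A$ be Christodoulou's space of asymptotically flat, spherically symmetric data on a future light cone with vertex on the centre, for which $\partial_r(r\phi)$ is absolutely continuous and of bounded variation. His results contain the following statement (see also the accounts in \cite{Chr:99b,Kom:13}).

\begin{thm}\label{thm-chr}(\cite{Chr:91,Chr:93,Chr:99a})
Let $\mathcal E\subseteq\mathcal A$ be the set of data for which the interior of the maximal future development is not a censored solution. Then $\mathcal E$ has positive codimension: through each of its points there is a line in $\mathcal A$ that meets $\mathcal E$ nowhere else, and these lines are pairwise disjoint.
\end{thm}

It remains to identify the boundary points of a censored solution. Bounds on the scalar field near $\mathcal B$ equivalent to those in the next proof were obtained by An and Zhang (\cite{AZ:20}). We give a short derivation in the regularity we need.

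\begin{lem}\label{lem-B}
Every point of $\mathcal B$ is a collapse point.
\end{lem}
\begin{pr}
Let $b=(u_*,v_*)\in\mathcal B$. As $\mathcal B$ is spacelike, the set $S=([u_0,u_*]\times[v_0,v_*])\setminus\{b\}$ lies in $Q$ and off the centre for $(u_0,v_0)$ close to $b$. Since $r(u_*,v)\to0$ as $v\to v_*$, we can choose $v_0$ with $r_v(u_*,v_0)<0$. We then choose $u_0$ with $r_v(\cdot,v_0)<0$ on $[u_0,u_*]$. By \eqref{eq-ray}, $r_v<0$ on $S$. By \eqref{eq-m}, $m$ is non-decreasing in both variables, so $m\geq m(u_0,v_0)>0$ on $S$. This gives (i) and (ii) of Definition \ref{def-coll}.

Reparametrize $u$ and $v$ so that $r_u=-1$ on $\{v=v_0\}$ and $r_v=-1$ on $\{u=u_0\}$. Equation \eqref{eq-r} reads
\[
\partial_v\log|r_u|=-\frac{2m\,r_v}{r(2m-r)} .
\]
The right-hand side has a continuous $u$-derivative, so $r_u\in\Con^1$. Likewise $r_v\in\Con^1$. Thus $r\in\Con^2$ and $\Omega^2=4r\,r_ur_v/(2m-r)\in\Con^1$.

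Put $\alpha=r\phi_u/r_u$ and $\beta=r\phi_v/r_v$. From \eqref{eq-r} and \eqref{eq-phi},
\[
\alpha_v=\frac{|r_v|}{r}(\beta-\alpha)-\frac{\Omega^2}{4r|r_u|}\,\alpha,\qquad
\beta_u=\frac{|r_u|}{r}(\alpha-\beta)-\frac{\Omega^2}{4r|r_v|}\,\beta .
\]
Let $K_0$ be strictly larger than $|\alpha|$ and $|\beta|$ on the two compact past sides of $S$. We claim that $|\alpha|,|\beta|<K_0$ on $S$. Otherwise choose a point with $\max(|\alpha|,|\beta|)\geq K_0$ and $u+v$ minimal, say with $|\alpha|\geq|\beta|$. There $v>v_0$ and $(\alpha^2)_v<0$. So $|\alpha|>K_0$ for slightly smaller $v$, contradicting minimality.

For a unit timelike vector $X$ on $Q$ the components $X^u,X^v$ have the same sign, and so
\[
G(X^*,X^*)=2(X^u\phi_u)^2+2(X^v\phi_v)^2\leq2K_0^2\,(Xr/r)^2 .
\]
Lemma \ref{lem-press} now gives (iii).
\end{pr}

\begin{lem}\label{lem-I}
Every point of $\mathcal I^+\cup\{i^+\}$ is at infinity.
\end{lem}
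\begin{pr}
Let $(u_*,v_*)$ be such a point. Choose $u_1<u_2<u_*$ close to $u_*$ and $v_1\in(u_2,v_*)$ close to $v_*$. On $[u_1,u_2]\times[v_1,v_*)$ we have $r_v>0$, by \eqref{eq-ray} and because $r\to\infty$ along each outgoing ray. From $m\geq0$ we get $\Omega^2\geq4|r_u|r_v$ and, by \eqref{eq-r}, $r_{uv}\leq0$. Hence
\[
\Omega^2(u,v)\geq4\,|r_u(u,v_1)|\;r_v(u_2,v).
\]
Use $-r(u,v_1)$ and $r(u_2,v)$ as null coordinates. The straight segment from $(u_1,v_1)$ to $(u_2,v)$ in these coordinates has squared length at least
\[
4\big(r(u_1,v_1)-r(u_2,v_1)\big)\big(r(u_2,v)-r(u_2,v_1)\big),
\]
which tends to infinity as $v\to v_*$.
\end{pr}

We have arrived at our main result.

\begin{thm}\label{thm-scc}
Every censored solution is future $\Con^0$-inextendible. In particular, for all data in $\mathcal A$ outside a set of positive codimension, the maximal future development under the Einstein--scalar field system is future $\Con^0$-inextendible.
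\end{thm}
\begin{pr}
The point $b_0$ is central, so Theorem \ref{thm-glob} applies by Lemmas \ref{lem-B} and \ref{lem-I}. The second statement follows from Theorem \ref{thm-chr}.
\end{pr}
Some exceptional set is unavoidable, in view of the naked singularities of \cite{Chr:94}. The criterion is also easy to check for other matter.

\begin{cor}
\leavevmode
\begin{enumerate}
\item Consider a Vaidya metric $-(1-2m(v)/r)\,dv^2+2\,dv\,dr+r^2d\omega^2$ with any $m\in\Con^2$. No exit lies over a future boundary point with $r=0$, $v$ finite and $m(v)>0$.
\item The Oppenheimer--Snyder spacetime (\cite{OS:39}) is future $\Con^0$-inextendible.
\end{enumerate}
\end{cor}
\begin{pr}
In both cases conditions (i) and (ii) of Definition \ref{def-coll} are evident at the non-central singular points in question.

(i) Here $G=2m'r^{-2}dv^2$. If $r\leq m$, then $|X^*v|=|Xv|\leq2|Xr|$ for unit timelike $X$. So \eqref{eq-press} holds and Theorem \ref{thm-local} applies.

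(ii) Outside the star $G=0$, and the proof of Lemma \ref{lem-I} applies to $\mathcal I^+\cup\{i^+\}$. Inside, $G=6mr^{-3}U^\flat\otimes U^\flat$, where the dust velocity $U$ satisfies $|U^*r|\leq1$ and $(Ur)^2\geq2m/r-1$. For small $r/m$ this gives $(Xr)^2\geq g(U,X)^2\,m/r$, hence \eqref{eq-press} with $K=6$.

At the surface of the star, $g_Q$ and $r$ are $\Con^1$ and smooth up to either side. Along a geodesic, $\dot r$ is then locally Lipschitz, and the formula for $\ddot r$ in Lemma \ref{lem-press} holds almost everywhere with a one-sided Hessian. So condition (iii) holds there too, and Theorem \ref{thm-glob} applies.
\end{pr}

\section{Slow collapse}\label{sec-slow}
We finally show that condition (iii) cannot be removed from Definition \ref{def-coll}.

\begin{thm}\label{thm-slow}
There is a smooth, increasing, concave function $a\colon(0,\infty)\to(0,\infty)$, with $a(0+)=0$ and $aa'\geq1$ near $0$, such that
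\[
M=(-\infty,0)\times\R^3,\qquad g=-dt^2+a(|t|)^2dy^2
\]
is not future $\Con^0$-inextendible.
\end{thm}

This spacetime satisfies the strong energy condition, since $a$ is concave. It is spherically symmetric with $r=a|y|$ and $2m=aa'^2|y|^3$, and its singularity is at finite conformal time. So conditions (i) and (ii) of Definition \ref{def-coll} hold at all points of the singularity with $y\neq0$.

Moreover, the singularity is strong in Tipler's sense along every timelike geodesic. Indeed, let $P$ be the momentum of the geodesic and $s$ its proper time. The normal Jacobi fields vanishing at a given point have an orthogonal basis with lengths $w\int w^{-2}ds$, where $w=a$ for two of them and $w=(a^2+|P|^2)^{1/2}$ for the third. As $ds\leq|dt|\leq a\,|da|$ near the singularity, the first two lengths tend to zero and the third stays bounded.

In two dimensions, extensions of Friedmann universes were found by Galloway and Ling (\cite{GL:17}). They rest on the fact that lengths along an almost null line can be shortened by a very small change of the metric. This works in one spatial direction only. We shorten the other two by the corrugations of Nash and Kuiper (\cite{Nas:54,Kui:55}, see \cite{Gro:86} for indefinite metrics), performed in the time direction.

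\begin{lem}\label{lem-corr}
Let $(T,dy^2)$ be a flat three-torus. On $\R\times T$ put $\eta=-dt^2+dy^2$, $e=dt^2+dy^2$ and $\Sigma=\{t=0\}$. Let $\zeta$ be a smooth one-form whose pullback to $\Sigma$ has length $\nu>0$, and suppose that $|\zeta|_e\leq2\nu$ along $\Sigma$. Then for $0<\delta<\delta_0$ and $t_0>0$ there is a diffeomorphism $\Phi$ of $\R\times T$ such that
\begin{enumerate}
\item $d\Phi=I+O(\delta)$, and $\Phi$ is the identity for $|t|\geq t_0$,
\item $\Phi^*\eta=\eta-\delta^2dy^2+\delta^2\nu^{-2}(\Phi^*\zeta)^2+O(\delta^3)$ at the points of $\Sigma$,
\item the length $\nu'$ of the pullback of $\Phi^*\zeta$ to $\Sigma$ satisfies $1-O(\delta^3)\leq(\nu'/\nu)^2\leq1+O(\delta^2)$.
\end{enumerate}
Norms refer to $e$. The number $\delta_0$ and the implied constants are absolute.
\end{lem}
\begin{pr}
Let $n$ be the pullback of $\zeta/\nu$ to $\Sigma$. We identify vectors and covectors on $T$. Cover $T$ by small balls with bounded overlap, on each of which $n$ varies by at most $\delta^2$. On each ball choose two constant orthonormal vectors perpendicular to the value of $n$ at its centre. With a quadratic partition of unity we get a finite decomposition
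\[
dy^2-n^2=\sum_kb_k^2\,\xi_k^2+O(\delta^2).
\]
Here $b_k$ is smooth and supported in one of the balls, $|b_k|\leq1$, and $\xi_k$ is a constant unit vector with $\xi_k\cdot n=O(\delta^2)$ on that ball. Only boundedly many $b_k$ are non-zero at each point.

Let $\varphi_k=\xi_k\cdot y/\lambda_k$, with $1\gg\lambda_1\gg\lambda_2\gg\dots$, and put
\begin{align*}
f&=\sqrt2\,\delta\sum_kb_k\lambda_k\sin\varphi_k,\\
w&=\frac{\delta^2}4\sum_kb_k^2\lambda_k\sin(2\varphi_k)\,\xi_k+2\delta^2\sum_{k<l}b_kb_l\lambda_l\cos\varphi_k\sin\varphi_l\;\xi_k .
\end{align*}
Up to errors that tend to zero with $\lambda_1$ and the ratios $\lambda_{k+1}/\lambda_k$, derivatives fall only on the fastest factor of each term. So $df=O(\delta)$, $dw=O(\delta^2)$, and the symmetric tensor $2\,dw\cdot dy$ equals the oscillating part
\[
\delta^2\sum_kb_k^2\cos(2\varphi_k)\,\xi_k^2+4\delta^2\sum_{k<l}b_kb_l\cos\varphi_k\cos\varphi_l\;\xi_k\xi_l
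\]
of $df^2$. Hence, for suitable $\lambda_k$, the map $F(y)=(f(y),y+w(y))$ is arbitrarily $\Con^0$-close to the inclusion of $\Sigma$ and satisfies
\[
F^*\eta=dy^2-\delta^2(dy^2-n^2)+O(\delta^4),\qquad dF(n)=n+O(\delta^3).
\]
The component of $\nu^{-1}F^*\zeta$ along $n$ is therefore $1+O(\delta^3)$, and its components perpendicular to $n$ are $O(\delta)$. This will give (iii).

Put $z=\zeta(\partial_t)/\nu$ on $\Sigma$, so that $|z|\leq2$. The future unit normal of $F$ is $\partial_t+O(\delta)$. Rescaling it by $1+O(\delta^2)$ and adding a tangent vector of size $O(\delta^2)$, we find a smooth field $Z=\partial_t+O(\delta)$ along $F$ with
\[
\eta(Z,dF(\cdot))=\delta^2z\,n,\qquad\eta(Z,Z)=-1+\delta^2z^2 .
\]
Fix a cutoff function $\chi$ supported in $(-1,1)$ and equal to $1$ near $0$, and set
\[
\Phi(t,y)=(t,y)+\chi(t/t_0)\,(f(y),w(y))+t\,\chi(t/t_1)\,(Z(y)-\partial_t).
\]
We choose the $\lambda_k$ so that $|f|+|w|\leq\delta t_0$, and then $t_1<t_0$ so that $t_1|dZ|\leq\delta$. Then (i) holds, and $\Phi$ is a diffeomorphism for small $\delta$. Along $\Sigma$ we have $\Phi=F$ and $\partial_t\Phi=Z$. This gives (iii), and it gives (ii) with $\zeta$ in place of $\Phi^*\zeta$. These two forms differ by $O(\delta\nu)$ along $\Sigma$, so (ii) follows.
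\end{pr}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-slow}:}]
We work on $\R\times\mathbb T^3$ and pass to the universal cover at the end. For $j\geq j_0$, with $j_0$ large, put
\[
\delta_j^2=\frac1{j\log j},\qquad a_{j_0}=1,\qquad a_{j+1}^2=(1-\delta_j^2)\,a_j^2 .
\]
Then $a_j\searrow0$. Let $\eta_j=-dt^2+a_j^2dy^2$ and $e_j=dt^2+a_j^2dy^2$. The form $\zeta=\sqrt{101}\,dt+10\,dy^1$ is a unit timelike form for $\eta_{j_0}$. So $h=\eta_{j_0}+2\zeta^2$ is Riemannian and $|\zeta|_h=1$. We use operator norms and write $C$ for absolute constants.

We construct diffeomorphisms $\Psi_j$, with $\Psi_{j_0}=\mathrm{id}$, and numbers $t_j\searrow0$. Put
\[
\zeta_j=\Psi_j^*\zeta,\qquad h_j=\Psi_j^*h,\qquad\hat g_j=(\Psi_j)_*\eta_j,\qquad A_j=\Psi_j(\{|t|\leq t_j\}).
\]
Let $\nu_j$ be the $e_j$-length of the pullback of $\zeta_j$ to $\Sigma$, with minimum $\underline\nu_j$ and maximum $\overline\nu_j$. Assume inductively that
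\begin{equation}\label{eq-ind}
\underline\nu_j\geq10,\qquad|\hat g_j-\eta_{j_0}|_h\leq\tfrac14\quad\text{on }A_j .
\end{equation}
Along $\Sigma$ this gives $|\eta_j^{-1}(\zeta_j,\zeta_j)+1|\leq\frac13$, hence $|\zeta_j|_{e_j}\leq2\nu_j$. It also gives $h_j\leq\frac43(\eta_j+2\zeta_j^2)\leq C\nu_j^2e_j$. Since $|X|_{e_j}=\sup_Y\eta_j(X,Y)/|Y|_{e_j}$ and $|\eta_j|_{h_j}\leq\frac54$, it follows that $e_j\leq C\nu_j^2h_j$ along $\Sigma$. We decrease $t_j$ so that $e_j\leq C\overline\nu_j^2h_j$ for $|t|\leq t_j$.

Now let $\Phi_j$ be given by Lemma \ref{lem-corr} for $(\mathbb T^3,a_j^2dy^2)$, $\zeta_j$, $\delta_j$ and $t_j$, and put $\Psi_{j+1}=\Psi_j\circ\Phi_j$. The three parts of the lemma give
\begin{align}
&e_j\leq C\,\overline\nu_j^2\,h_{j+1}&&\text{for }|t|\leq t_j,\label{eq-a}\\
&|\eta_{j+1}-\Phi_j^*\eta_j|_{h_{j+1}}\leq\eps_j:=\delta_j^2\,\underline\nu_j^{-2}+C\delta_j^3\,\overline\nu_j^2&&\text{along }\Sigma,\label{eq-b}\\
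&(1+\tfrac12\delta_j^2)\,\nu_j^2\leq\nu_{j+1}^2\leq(1+C\delta_j^2)\,\nu_j^2&&\text{along }\Sigma.\label{eq-c}
\end{align}
By \eqref{eq-b} we can choose $t_{j+1}<t_j/2$ such that $|\hat g_{j+1}-\hat g_j|_h\leq2\eps_j$ on $A_{j+1}$. This set lies in the interior of $A_j$. By \eqref{eq-c},
\[
\delta_j^2\,\underline\nu_j^{-2}\leq4\big(\underline\nu_j^{-2}-\underline\nu_{j+1}^{-2}\big),\qquad\overline\nu_j^2\leq100\,(\log j)^C .
\]
So the partial sums of $\sum2\eps_j$ are at most $\frac8{100}+C\sum_{j\geq j_0}j^{-3/2}(\log j)^C$. This is less than $\frac14$ for large $j_0$, and \eqref{eq-ind} propagates.

Each $t_j$ may be decreased at will before $\Phi_j$ is chosen. So we can arrange that the piecewise linear function through the points $(t_j,a_j)$ is concave and has slope at least $1/a_{j+3}$ on $[t_{j+1},t_j]$. Extend it linearly beyond $t_{j_0}$ and round off its corners. The resulting function $a$ has the properties in the statement, and $a_{j+2}\leq a\leq a_j$ on $[t_{j+1},t_j]$.

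Let $g=-dt^2+a(|t|)^2dy^2$ on $\{t\neq0\}$. For $t_{j+1}\leq|t|\leq t_j$ we have $|g-\Phi_j^*\eta_j|_{e_j}\leq C\delta_j$. By \eqref{eq-a},
\begin{equation}\label{eq-d}
|(\Psi_{j+1})_*g-\hat g_j|_h\leq C\delta_j\overline\nu_j^2\leq Cj^{-1/2}(\log j)^C\quad\text{on }A_j\setminus A_{j+1}.
\end{equation}
On $\{|t|\geq t_j\}$ all $\Psi_i$ with $i\geq j$ agree. They define a diffeomorphism $\Psi$ from $\{t\neq0\}$ onto the complement of $A=\bigcap_jA_j$. Put $\tg=\Psi_*g$ off $A$ and $\tg=\lim\hat g_j$ on $A$. By \eqref{eq-d} and the summability of the $\eps_j$,
\[
\sup_{A_j}|\tg-\hat g_j|_h\to0 .
\]
Each $A_j$ is a neighborhood of $A$, so $\tg$ is continuous. For large $j_0$ we have $|\tg-\eta_{j_0}|_h\leq\frac12$ on $A_{j_0}$, so $\tg$ is Lorentzian. Thus $\Psi$ embeds $(\{t<0\},g)$ isometrically into an extension.

Finally, the straight lines that are $\eta_{j_0}$-orthogonal to $\ker\zeta$ are $\tg$-timelike in $A_{j_0}=\{|t|\leq t_{j_0}\}$. They run to the future from $\{t=-t_{j_0}\}$, which lies in $\Psi(\{t<0\})$, to $\{t=t_{j_0}\}$, which does not.
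\end{proof}

\section{Conclusion}
We have proved that the generic solutions of Christodoulou's model admit no continuous future extension, symmetric or not. The obstruction lies in the time separation between a maximal curve and a rotated copy of it. It applies to every trapped spherical singularity with mass bounded below and pressure bounded as in \eqref{eq-press}. On the other hand, the collapse of all volumes does not by itself obstruct a continuous extension, even under the strong energy condition.

Our notion of genericity is that of Theorem \ref{thm-chr}. Since Theorem \ref{thm-scc} holds for every censored solution, any analogue of Theorem \ref{thm-chr} for more regular data would give the $\Con^0$-formulation for those data as well.

We do not know whether \eqref{eq-press} can be replaced by the dominant energy condition. It also remains to decide whether \eqref{eq-press} holds on the spacelike part of the singularity for charged scalar fields or for Vlasov matter.

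\end{document}
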